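\documentclass{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{claim}{Claim}[theorem]
\newenvironment{claimproof}[1]{\medskip\noindent{\it Proof of Claim #1:}\ }{\hfill$\lozenge$\medskip}

\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\QI}{QI}
\newcommand{\gate}{\mathfrak{g}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}
\title[Thick RACGs split or are rigid]{Thick right-angled Coxeter groups either split or are quasiisometrically rigid}
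\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a right-angled Coxeter group with polynomial divergence of degree at least two either splits over a subgroup that is virtually contained in a special subgroup of lower divergence, or is quasiisometrically rigid. In the second case every quasiisometry is close to an automorphism of one locally finite graph, and every finitely generated group quasiisometric to the Coxeter group acts geometrically on that graph.
\end{abstract}

\maketitle

\section{Introduction}

A right-angled Coxeter group (RACG) is \emph{thick} if it has polynomial divergence. Every 1--ended RACG is either thick or relatively hyperbolic \cite{BHS17cox}, and the degree of divergence of a thick one is an integer that can be computed from the presentation graph \cite{Lev22}. Degree one is the case of direct products. Degree two already contains, up to commensurability, every 1--ended, irreducible right-angled Artin group (RAAG). The quasiisometry classification of thick RACGs is one of the main open problems about these groups \cite{Dani,CDEK}.

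Progress has come from groups that split. Nguyen and Tran \cite{NT} treated planar graphs, Edletzberger \cite{Edl} used JSJ decompositions, and Cashen, Dani, Edletzberger, and Karrer \cite{CDEK} gave criteria for being quasiisometric to a RAAG. Cashen \cite{Cas} determined the 2--dimensional RACGs that are quasiisometric to a RAAG defined by a tree, and proved that they contain such a RAAG with finite index. He observed that a conclusion of this kind is normally a symptom of rigidity, whereas these groups are very flexible. Even the RAAGs with finite outer automorphism group, whose quasiisometries are well understood \cite{BKS,Hua17b,HK}, admit quasiisometries of arbitrarily large distortion. All of these RAAGs split over subgroups of direct products.

We prove that, among irreducible thick RACGs, splitting is the only source of flexibility. Suppose that $W$ is a RACG, of any dimension, whose divergence is polynomial of degree at least two. Suppose that $W$ does not split over a subgroup that is virtually contained in a special subgroup whose divergence has smaller degree. Then there is a locally finite graph $X$, quasiisometric to $W$, such that every quasiisometry of $X$ is at bounded distance from an automorphism, and every finitely generated group quasiisometric to $W$ acts geometrically on $X$. See Theorem~\ref{main}. The hypothesis can be read off from the presentation graph. For quadratic divergence it says that no subset of a thick join separates the graph. The published rigidity theorems for RACGs that we know of, such as \cite{BX}, concern hyperbolic groups or lattices, and depend on the analysis of a boundary or on the geometry of a symmetric space or building.

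The proof has two parts. The first shows that quasiisometries permute the maximal products of a RACG, and hence permute the larger special subgroups obtained by chaining products together. The second shows that, if none of these subgroups separates, then the way they intersect determines their relative positions up to an error that does not depend on the quasiisometry.

The conclusion is a common model geometry, rather than commensurability. It cannot be improved to say that $W$ has finite index in its quasiisometry group; see Example~\ref{ex:crown}. We do not classify the groups that do split.

\subsection*{Attributions}
In dimension two the invariance of maximal products is due to Oh \cite{Oh}. Our proof in general dimension rests on the quasiflats theorem of Behrstock, Hagen, and Sisto \cite{BHS21}, who also proposed coning off products in order to reach flats of lower rank. Stable subgraphs, and the method of propagating them by intersections and parallel sets, come from Huang's work on RAAGs \cite{Hua17b}. Our analysis of intersections of quasiflats adapts \cite{Hua17a}; compare also \cite{BBP}.

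The principle that connectivity at infinity of a coned-off space controls distances in the original space goes back to Rafi and Schleimer \cite{RS}, and was extended to hierarchically hyperbolic spaces by Russell \cite[Appendix]{GHPS}. Mu \cite{Mu} has shown that, for a 1--ended RACG, such connectivity is equivalent to having no splitting over a subgroup of a product. In the quadratic case our Claim~\ref{cl:connected} is close to one direction of that theorem. These works do not bound the distortion of a quasiisometry in terms of the group alone, which is what rigidity requires.

\section{Preliminaries}

\subsection{Terminology}
Throughout, $\Gamma$ is a finite simplicial graph with $n$ vertices, and $W=W_\Gamma$. We identify a set of vertices with the subgraph it induces. The \emph{link} $\lk(T)$ is the set of vertices adjacent to every vertex of $T$, and $\st(T):=T\cup\lk(T)$. A \emph{non-edge} is a pair of distinct, non-adjacent vertices.

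The \emph{core} $T^\infty$ is the union of the non-edges of $T$, and $T$ is \emph{coneless} if $T=T^\infty$. A graph is \emph{irreducible} if it is not a join. The \emph{factors} of $T$ are the irreducible join factors of its core, and $T$ is a \emph{thick join} if it has at least two factors. A set $Z$ \emph{separates} if $\Gamma-Z$ is disconnected.

We identify $W$ with the vertex set of its Cayley graph, and write $d$ for the word metric. An element $x$ is a \emph{prefix} of $y$ if it lies on a geodesic from $1$ to $y$. The \emph{support} of $x$ is the set of letters in a reduced word for $x$. A generator $s$ is a \emph{descent} of $x$ if $|xs|<|x|$. The descents of $x$ form a clique.

Unless otherwise stated, a quasiisometry is a map from $W$ to itself, and $\bar f$ is a coarse inverse of $f$. The group of quasiisometries modulo bounded distance is $\QI(W)$. A bound is \emph{uniform} if it depends only on $\Gamma$ and the quasiisometry constants.

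\subsection{Parabolic subgroups and convex sets}
The Cayley graph is median, and its walls correspond to the reflections of $W$. Each wall is labelled by a generator, and crossing walls have adjacent labels. Thus, among any $n+1$ walls there are two that do not cross. A \emph{special coset} $gW_T$ is convex, and the walls that cross it are those whose reflections lie in the \emph{parabolic subgroup} $gW_Tg^{-1}$. We call $T$ the \emph{type} of both, and we apply the words core and coneless to parabolic subgroups according to their types. A \emph{line} is a parabolic subgroup whose type is a non-edge.

We use the following standard facts; see \cite{AM,Dav}.
\begin{enumerate}[(P1)]
\item Intersections and centralizers of parabolic subgroups are parabolic. A parabolic subgroup contained in $W_T$ is conjugate in $W_T$ to a special subgroup, and it has type $T$ only if it equals $W_T$.
\item If $T$ is coneless then $W_T$ has centralizer $W_{\lk(T)}$ and normalizer $W_{\st(T)}$. Consequently, $W_T\leq xW_Zx^{-1}$ if and only if $T\subset Z$ and $x\in W_{\lk(T)}W_Z$.
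\item The coarse intersection of finitely many subgroups is their intersection. A coneless parabolic subgroup is generated by the lines it contains. If it lies in a bounded neighborhood of a parabolic subgroup $P'$ then it is contained in the core of $P'$.
\item Let $T$ be irreducible with at least two vertices, and let $w$ be the product of its vertices in some order. The words $w^N$ are reduced, and the reflections in the walls crossed by any one copy of $w$ generate $W_T$.
\end{enumerate}
For a nontrivial coneless $P=gW_Tg^{-1}$, write $N(P)$ for its normalizer and $C(P):=gW_{\st(T)}$ for its \emph{parallel set}. This is the union of the special cosets of coneless type at finite Hausdorff distance from $P$. A wall crosses $C(P)$ if and only if its reflection lies in $N(P)$. If $P\leq P'$ then $C(P)$ meets $C(P')$, by (P1).

A convex set $Y$ has a 1--Lipschitz gate map $\gate_Y\colon W\to Y$. The walls separating $x$ from $\gate_Y(x)$ are those separating $x$ from $Y$.
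\begin{enumerate}[(C1)]
\item If $Y$ and $Y'$ are convex then $\gate_Y(Y')$ is convex, is crossed exactly by the walls that cross both, and is parallel to $\gate_{Y'}(Y)$. If $d(Y,Y')\leq r$ then it is at Hausdorff distance at most $2r$ from the set of points within $r$ of both. If $Y$ and $Y'$ are special cosets then so is $\gate_Y(Y')$, and its type is contained in both of their types.
\item If $l$ convex sets are pairwise within distance $c$ then some point is within $lc$ of all of them.
\end{enumerate}
For (C2), start at any point and apply the $l$ gate maps in turn. A wall separating the result from one of the sets separates that set from a later one.

\subsection{The hypergraph index}
Let $\cT_0$ be the set of maximal thick joins of $\Gamma$. Given $\cT_i$, divide it into \emph{classes} by the equivalence relation generated by sharing a non-edge. For a class $\cK$, put
\[\cK^+:=\bigcup\{\,T\cup\lk(u)\mid T\in\cK,\ u\subset T\text{ a non-edge}\,\},\]
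and let $\cT_{i+1}$ consist of the sets $\cK^+$. These are the hyperedges of Levcovitz's hypergraphs \cite{Lev19}, omitting those that generate 2--ended subgroups. The \emph{hypergraph index} of $\Gamma$ is the least $h$ such that $\Gamma\in\cT_h$. Every thick join lies in a member of each $\cT_i$, and every member of $\cT_i$ has index at most $i$.

\begin{theorem}[Levcovitz \cite{Lev22}]\label{thm:lev}
The divergence of $W$ is polynomial of degree $h+1$ if and only if $\Gamma$ has hypergraph index $h$.
\end{theorem}

In particular, a special subgroup quasiisometric to that of a thick join is itself defined by a thick join.

\subsection{Quasiflats}\label{sec:quasiflats}
Let $\cS$ be a set of maximal thick joins that is a union of classes, but is not all of $\cT_0$. Let $\hat d$ be the word metric on $W$ with respect to $\Gamma\cup\bigcup_{J\in\cS}W_J$. A thick join \emph{survives} if it shares no non-edge with a member of $\cS$. A thick join that shares a non-edge with a surviving one also survives.

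If $Y$ is a convex subset of a special coset of surviving type, then by (C1) each coset of $W_J$, for $J\in\cS$, has gate of diameter at most $n$ in $Y$. Hence
\begin{equation}\label{eq:gate}
d(\gate_Y(x),\gate_Y(y))\leq n\,\hat d(x,y)\qquad\text{for all }x,y\in W.
\end{equation}
In particular, $d$ and $\hat d$ are biLipschitz equivalent on $Y$.

Let $k\geq2$ be the largest number of factors of a surviving join. A \emph{top join} is a coneless surviving join with $k$ factors. Its factors contain no induced squares, so they define hyperbolic groups. An \emph{orthant} is a product of $k$ geodesic rays, one in each factor of a coset of a top join.

\begin{theorem}[{Behrstock, Hagen, and Sisto \cite[Theorem~A, Lemma~4.15]{BHS21}}]\label{thm:bhs}
The image of a quasiisometric embedding $q\colon\mathbb{R}^k\to(W,\hat d)$ is at finite $\hat d$--Hausdorff distance from a finite union of orthants. If there are at most $N$ orthants, all lying in a special coset $Y$, then the image is within $\hat d$--distance $D$ of $Y$, where $D$ depends only on $\Gamma$, $N$, and the constants of $q$.
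\end{theorem}

The cited results are stated for asymphoric hierarchically hyperbolic spaces of rank $k$, and they apply as follows. The group $W$ is hierarchically hyperbolic, with one domain for each parallelism class of special cosets. Orthogonality corresponds to joins, and a domain is unbounded exactly when its type is irreducible with at least two vertices \cite{BHS17,BHS21}. The space $(W,\hat d)$ is the factored space in which the domains whose types lie in members of $\cS$ are coned off. It is hierarchically hyperbolic with respect to the remaining domains \cite[Proposition~2.4]{BHS17asdim}. Its rank is $k$, and it is asymphoric because there are finitely many orbits of domains. By \eqref{eq:gate} its standard orthants agree with ours up to finite Hausdorff distance. Finally, special cosets are uniformly hierarchically quasiconvex, so the hull of a subset of $Y$ is uniformly close to $Y$.

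\section{Stable subgraphs}

\begin{definition}
A set $T\subset\Gamma$ is \emph{stable} if every quasiisometry sends $W_T$ to within uniformly bounded Hausdorff distance of a special coset.
\end{definition}

Precomposing with translations, the same is then true of every coset of $W_T$. If $P$ is a parabolic subgroup of stable, coneless type, let $f_*P$ be the unique coneless parabolic subgroup at finite Hausdorff distance from $f(P)$. The type of $f_*P$ is stable: if $f(W_T)$ is close to $gW_U$, then for every quasiisometry $f'$ the set $f'(W_U)$ is close to $f'g^{-1}f(W_T)$. Thus, $\QI(W)$ acts on these subgroups, preserving inclusions.

\begin{lemma}\label{lem:closure}
If $T$ and $T'$ are stable and $c\notin T$ then $T^\infty$, $T\cap T'$, and $T\cap\lk(c)$ are stable. If $T$ is also nonempty and coneless then $\st(T)$ is stable. More precisely, for $P$ of type $T$, the set $f(C(P))$ is uniformly close to $C(f_*P)$.
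\end{lemma}
\begin{proof}
The statement about the core is clear. The gates of $W_{T'}$ and $cW_T$ in $W_T$ are $W_{T\cap T'}$ and $W_{T\cap\lk(c)}$. Apply (C1) to these cosets and to the cosets near their images.

Each coset $xW_T\subset C(P)$ is sent uniformly close to a special coset of coneless type at finite Hausdorff distance from $f_*P$. Such a coset lies in $C(f_*P)$. Conversely, $C(f_*P)$ is covered by the translates of one such coset by elements $g\in N(f_*P)$. The quasiisometries $\bar fgf$ have uniform constants and fix $P$, so they send $xW_T$ uniformly close to a subset of $C(P)$.
\end{proof}

Let $J$ be a maximal thick join with factors $A_1,\dots,A_m$. By maximality, $J=\st(A_i)$ for every $i$. It follows that:
\begin{equation}\label{eq:max}
\text{every thick join containing $J^\infty$ is contained in $J$.}
\end{equation}
Indeed, write the thick join as $B*B'$ with both sides incomplete and $A_1\subset B$. Then $B'\subset J$, so $B'$ meets, and hence contains, some $A_j$. Then $B\subset J$.

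\begin{lemma}\label{lem:spread}
If a stable subset of a thick join shares a non-edge with a maximal thick join $J$, then $J$ is stable.
\end{lemma}
\begin{proof}
Call a stable subset of a thick join \emph{good}. If a coneless set $U\subset J$ lies in a good set, let $S_U$ be a minimal good set containing $U$. It is coneless. For $c\in\lk(U)-S_U$ the set $S_U\cap\lk(c)$ is good and contains $U$, so $c\in\lk(S_U)$. Since the factors of $J$ are irreducible, each factor that lies in $\lk(U)$ is contained either in $S_U$ or in $\lk(S_U)$.

First take $U$ to be the shared non-edge, and suppose $U\subset A_1$. Then $A_2$ is contained in $S_U$, or else in the thick join $\st(S_U)$, which is stable. In both cases $A_2$ lies in a good set, so we may put $S:=S_{A_2}$. Every factor of $J$ is contained in $S$ or in $\lk(S)$. If $A_i\subset\lk(S)$ for some $i$ then $S\subset\st(A_i)=J$. Otherwise $J^\infty\subset S$, and $S\subset J$ by \eqref{eq:max}. So $S$ is a union of factors of $J$, and $J=\st(S)$ is stable.
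\end{proof}

\begin{theorem}\label{thm:products}
Every maximal thick join is stable, and quasiisometries permute the conjugates of the subgroups $W_{J^\infty}$, for $J\in\cT_0$.
\end{theorem}
\begin{proof}
Let $\cS$ be the set of stable maximal thick joins. It is a union of classes, by Lemma~\ref{lem:spread}.

Let $J\in\cS$, and suppose $f(W_J)$ is uniformly close to $gW_U$. Then $U$ is a stable thick join, so a maximal thick join $J'\supset U$ belongs to $\cS$. The set $\bar f(gW_{J'})$ is close to a coset of a thick join, and it coarsely contains $W_J$. By (P3) and \eqref{eq:max} it is at finite Hausdorff distance from $W_J$. Hence $U$ and $J'$ have the same core. This proves the second assertion for the members of $\cS$.

Suppose that $\cS\neq\cT_0$, and use the notation of Section~\ref{sec:quasiflats}. By the previous paragraph, every quasiisometry $f$ is also a quasiisometry of $(W,\hat d)$, with uniform constants. We will find a stable top join, which contradicts Lemma~\ref{lem:spread}. In Steps 1--4, coarse notions refer to $\hat d$.

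\medskip
{\bf Step 1: The complex of orthants.}
A \emph{direction} is a class, under finite $d$--Hausdorff distance, of geodesic rays in factors of cosets of top joins. For a direction $r$, let $P(r)$ be the smallest parabolic subgroup that has a bounded $d$--neighborhood containing the ray. It exists by (P1) and (P3). It is infinite, coneless, and hyperbolic, so it has irreducible type, and $r\in\partial P(r)$.

Form a simplicial complex whose \emph{top simplices} are the sets of $k$ directions with pairwise commuting groups $P(r)$. By (P1) and (P2), such groups are simultaneously conjugate to the factors of a top join. So top simplices correspond to classes of orthants. For a simplex $\sigma$, let $O(\sigma)$ be the product of the convex hulls of rays representing its vertices. For a finite subcomplex $K$, let $O(K)$ be the union of the $O(\sigma)$. These sets are defined up to finite Hausdorff distance, because in a hyperbolic special subgroup the hull of a ray stays close to the ray.

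The gate of $O(\sigma')$ in $O(\sigma)$ is convex, so it is a product of convex subsets of the factors. Each of these is either bounded or coarsely the whole ray. The gate is therefore coarsely a face of $O(\sigma)$. It is parallel to a face of $O(\sigma')$, so it is coarsely $O(\sigma\cap\sigma')$. By \eqref{eq:gate}, a point of $O(\sigma)$ at $\hat d$--distance $t$ from $O(\sigma')$ is within $nt$ of this gate.

Consequently, $O(K)$ determines $K$, and the coarse intersection of $O(K)$ and $O(K')$ is $O(K\cap K')$. The growth degree of $O(K)$ is $\dim K+1$.

Call $K$ a \emph{cycle} if $O(K)$ is at finite Hausdorff distance from a $k$--dimensional quasiflat. By Theorem~\ref{thm:bhs}, $f$ permutes the cycles. Every codimension one face of a top simplex of a cycle lies in a second top simplex of the cycle. Otherwise, by the estimate above, the quasiflat would contain arbitrarily large balls modelled, with fixed constants, on half-balls. An asymptotic cone would then give a homeomorphism between $\mathbb{R}^k$ and a half-space.

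\medskip
{\bf Step 2: Atoms.}
Let $\tau=\{r_1,\dots,r_k\}$ be a top simplex, and let $H_i$ be the core of the centralizer of $\prod_{j\neq i}P(r_j)$. This group contains $P(r_i)$, and it is hyperbolic by the choice of $k$. The directions that complete $\tau-\{r_i\}$ to a top simplex are the points of $\partial H_i$.

Call $r_i$ \emph{flat} if $H_i$ is a line, in which case $P(r_i)=H_i$. Call it \emph{branching} otherwise, in which case $\partial H_i$ is infinite. Let $E(\tau)$ be the join of the two-point sets $\partial H_i$ for the flat $r_i$. The \emph{atom} $A(\tau)$ is the join of $E(\tau)$ with the simplex spanned by the branching vertices. All top simplices of $A(\tau)$ have the same groups $P(r_i)$, so they define the same atom. By Step 1, every cycle containing $\tau$ contains $A(\tau)$.

Conversely, $A(\tau)$ is an intersection of finitely many cycles. To see this, choose $\bar r_j\in\partial P(r_j)-\{r_j\}$ for each $j$. The join of the pairs $\{r_j,\bar r_j\}$ is a cycle, represented by a product of geodesics. For each branching $r_i$ we get another cycle on replacing $\bar r_i$ by a third point of $\partial H_i$. These cycles intersect in $A(\tau)$.

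Thus, the atoms are the minimal complexes among the finite intersections of cycles that have dimension $k-1$. It follows that $f$ permutes the atoms.

\medskip
{\bf Step 3: Faces of atoms.}
Let $A$ be an atom. For a branching vertex $r_i$, let $A^i$ be the subcomplex obtained by deleting $r_i$. We show that the $A^i$ are the maximal complexes among the $(k-2)$--dimensional intersections of $A$ with other atoms.

Suppose that $B\neq A$ is an atom containing $\tau-\{r_i\}$, where $\tau$ is a top simplex of $A$. Let $r'$ complete this face in $B$. Distinct atoms share no top simplex, so $r_i$ is branching in $A$ and $r'$ is branching in $B$. Thus $r'$ belongs to every top simplex of $B$. If $r_i$ were a vertex of $B$ then $P(r_i)$ would commute with $P(r')$, giving a surviving join with $k+1$ factors. Hence $A\cap B\subset A^i$. Equality is attained by taking $r'\neq r_i$ to be a translate of $r_i$ by an element of $P(r_i)$.

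So if $f$ sends $A(\tau)$ to $A(\tau')$ then it matches up the subcomplexes $A^i$. Taking intersections, it sends $E(\tau)$ to $E(\tau')$. It also induces a bijection $r\mapsto r'$ of branching vertices, sending $E(\tau)*r$ to $E(\tau')*r'$.

\medskip
{\bf Step 4: Products.}
Let $T$ be a top join that is maximal under inclusion, with factors $T_1,\dots,T_k$. Call $r\in\partial W_{T_i}$ \emph{generic} if $P(r)=W_{T_i}$. By (P4), both ends of the axis of the element $w$ described there are generic. So every point of $W_T$ lies on a \emph{generic flat}, by which we mean a $W_T$--translate of the product of these $k$ axes.

If $\tau$ consists of generic directions then $H_i=W_{T_i}$, by maximality. Hence $E:=E(\tau)$ is the same for all such $\tau$, and so is its image $E'$. For each generic branching direction $r$, the direction $r'$ of Step 3 is determined by the image of $E*r$, so it is also independent of $\tau$.

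For each $T_i$ that is not a non-edge, let $P_i'$ be the smallest parabolic subgroup containing $P(r')$ for all generic $r\in\partial W_{T_i}$. Generic directions from different factors lie in a common atom, and centralizers of parabolic subgroups are parabolic. Therefore the $P_i'$ commute with each other and with the lines that define $E'$. The product of all of these groups is a parabolic subgroup whose type is a top join. Enlarge it to one whose type is a maximal top join, and let $Y$ be a corresponding special coset.

A generic flat is a union of atoms, so its image is at finite Hausdorff distance from a union of at most $2^k$ orthants in $Y$. By Theorem~\ref{thm:bhs}, the image lies in a uniform $\hat d$--neighborhood of $Y$. Hence so does $f(W_T)$.

\medskip
{\bf Step 5: Return to the word metric.}
Let $x\in W_T$, $y:=f(x)$, and $z:=\gate_Y(y)$. By Step 4 and \eqref{eq:gate}, $\hat d(y,z)$ is uniformly bounded. Choose $x'\in W_T$ at a large, uniformly bounded distance from $x$, and define $y'$ and $z'$ in the same way. By \eqref{eq:gate} we can arrange that $d(z,z')>n$. Then the set $U$ of labels of walls separating $z$ from $z'$ contains a non-edge, which lies in a surviving join.

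Let $\mathcal{H}$ be the set of walls that separate $Y$ from both $y$ and $y'$. All but $d(y,y')$ of the walls separating $y$ from $z$ belong to $\mathcal{H}$. Every wall in $\mathcal{H}$ crosses every wall separating $z$ from $z'$, so its label is in $\lk(U)$. The walls in $\mathcal{H}$ are those that separate $z$ from the median of $z$, $y$, and $y'$, so this median lies in $zW_{\lk(U)}$.

If $\lk(U)$ is a clique then $|\mathcal{H}|\leq n$. Otherwise $\st(U)$ is a surviving join, and \eqref{eq:gate}, applied to $zW_{\lk(U)}$, gives $|\mathcal{H}|\leq n\,\hat d(y,z)$. In both cases $d(y,z)$ is uniformly bounded. So $f(W_T)$ lies in a uniform $d$--neighborhood of $Y$.

By the same argument, $\bar f(Y)$ lies in a uniform neighborhood of a coset $Y'$ of a maximal top join. This coset coarsely contains $W_T$, so it is parallel to $W_T$, by (P3) and maximality. The link of $T$ is a clique, by the choice of $k$, so $Y'$ is within Hausdorff distance $n$ of $W_T$. Hence $f(W_T)$ is uniformly close to $Y$, and $T$ is stable.
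\end{proof}

Let $\cP_i$ be the set of conjugates of the subgroups $W_{T^\infty}$, for $T\in\cT_i$. Make it into a graph by joining two subgroups whose intersection is infinite. For a class $\cK\subset\cT_i$, put
\[\cP(\cK):=\{gW_{T^\infty}g^{-1}\mid T\in\cK,\ g\in W_{\cK^+}\}.\]

\begin{corollary}\label{cor:hierarchy}
For every $i$, the members of $\cT_i$ are stable, and quasiisometries act on $\cP_i$ by graph automorphisms. The components of $\cP_i$ are the conjugates of the sets $\cP(\cK)$. A quasiisometry sends $W_{\cK^+}$ uniformly close to the special coset that corresponds to the image of $\cP(\cK)$.
\end{corollary}
\begin{proof}
Every generator in $\cK^+$ either normalizes some $W_{T^\infty}$, with $T\in\cK$, or centralizes a line in it. So $\cP(\cK)$ is connected. Conversely, suppose that $T\in\cK$ and $T'\in\cT_i$, and that $W_{T^\infty}\cap gW_{T'^\infty}g^{-1}$ is infinite. The intersection contains $g_0W_ug_0^{-1}$ for some $g_0\in W_T$ and some non-edge $u\subset T$. By (P2), $u\subset T'$ and $g\in g_0W_{\lk(u)}W_{T'}$. So $T'\in\cK$ and $g\in W_{\cK^+}$. Thus $\cP(\cK)$ is a component. The union of the parallel sets of its vertices is $W_{\cK^+}$.

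Now induct on $i$, starting from Theorem~\ref{thm:products}. If quasiisometries permute $\cP_i$ then they permute its components, by (P3). By Lemma~\ref{lem:closure} they send parallel sets uniformly close to parallel sets. This gives the last assertion for $i$, and hence the first for $i+1$.
\end{proof}

\section{Rigid RACGs}

Cone vertices of $\Gamma$ contribute only a finite direct factor, so we assume there are none. Suppose that $\Gamma$ has hypergraph index $h$, with $1\leq h<\infty$. Call $Z\subset\Gamma$ \emph{small} if its core is contained in a member of $\cT_{h-1}$.

If a small set $Z$ separates then $W$ splits over $W_Z$. By Theorem~\ref{thm:lev}, this subgroup is virtually contained in a special subgroup whose divergence has degree at most $h$, while that of $W$ has degree $h+1$. So the following theorem implies the statement in the introduction.

\begin{theorem}\label{main}
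Let $\Gamma$ be a graph with no cone vertex and with hypergraph index $h$, where $1\leq h<\infty$. If no small set separates $\Gamma$ then:
\begin{enumerate}
\item There is a constant $\kappa$, depending only on $\Gamma$, such that every quasiisometry of $W$ is at bounded distance from a $(\kappa,\kappa)$--quasiisometry.\label{it:uniform}
\item $W$ acts geometrically on a connected, locally finite graph $X$ such that every quasiisometry of $X$ is at bounded distance from an automorphism.\label{it:graph}
\item Every finitely generated group quasiisometric to $W$ acts geometrically on $X$.\label{it:groups}
\end{enumerate}
\end{theorem}
\begin{proof}
The graph $\Gamma$ is irreducible and is not small. Cliques, thick joins, and subsets of small sets are small. If $Z$ is small then $\Gamma-Z$ is nonempty and connected. Moreover, every $s\in Z$ has a neighbor outside $Z$, since otherwise $Z-\{s\}$ would separate. Call an element of $W$ \emph{small} if its support is small.

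A class $\cK\subset\cT_{h-1}$ is \emph{full} if $\cK^+=\Gamma$. Full classes exist, by the definition of $h$. Fix one, and call a set \emph{$\cK$--small} if its core lies in a member of $\cK$. A thick join that shares a non-edge with a $\cK$--small set is $\cK$--small. In particular, if $T$ is nonempty, coneless, and $\cK$--small then $\st(T)$ is $\cK$--small.

Let $\cG=\cG_\cK$ be the graph whose vertices are the parabolic subgroups of nonempty, coneless, stable, $\cK$--small type, with an edge for each proper inclusion. Its \emph{maximal vertices} are those that are maximal under inclusion. They are the maximal members of $\cP(\cK)$. The type of a maximal vertex has a clique as its link, so a maximal vertex has finite index in its normalizer. By Corollary~\ref{cor:hierarchy}, a quasiisometry sends the maximal vertices of $\cG_\cK$ bijectively to those of $\cG_{\cK'}$, for some full class $\cK'$.

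The proof depends on four claims, each of which is used for the next. We state them, deduce the theorem from the last, and then prove them.

\begin{claim}\label{cl:progress}
Let $T$ be irreducible and not small. For every $r$ there is $N$ with the following property. If a reduced word for $x$ contains $N$ disjoint subwords that each involve every vertex of $T$, then $x$ is not a product of $r$ small elements.
\end{claim}

\begin{claim}\label{cl:connected}
Suppose that $B\subset W$ is closed under taking prefixes, and that for some $r$ every element of $B$ is a product of $r$ small elements. Then $W-B$ is nonempty and connected in the Cayley graph.
\end{claim}

\begin{claim}\label{cl:detour}
Let $P$ and $P'$ be maximal vertices of $\cG$, and let $M$ be a parabolic subgroup that is virtually contained in neither. Then there is a path in $\cG$ from $P$ to $P'$ with no vertex $Q$ such that $M\leq N(Q)$.
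\end{claim}

\begin{claim}\label{cl:bounded}
For any two maximal vertices $P$ and $P'$ of $\cG$ there is a constant $c$ such that $d(C(f_*P),C(f_*P'))\leq c$ for every quasiisometry $f$, whatever its constants.
\end{claim}

Assume the claims. Call a bound \emph{absolute} if it does not depend on the quasiisometry, and write $P^x:=xPx^{-1}$.

The intersection of all conjugates of a maximal vertex is a proper, normal parabolic subgroup. It is trivial, because $\Gamma$ is irreducible. By (P1) there are finitely many maximal vertices $P_1,\dots,P_l$ with trivial intersection. For any $f$ and $x$, the groups $N(f_*P_i^x)$ then have finite intersection. This implies:
\begin{equation}\label{eq:pin}
\text{the points within $r$ of every $C(f_*P_i^x)$ form a set of diameter at most $2lr+n$.}
\end{equation}
Indeed, at most $n$ walls cross all $l$ of the parallel sets. Any other wall that separates two such points separates one of them from one of the parallel sets.

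For each $r$, only finitely many maximal vertices $P$ have $d(1,C(P))\leq r$. Apply Claim~\ref{cl:bounded} to the quasiisometry $y\mapsto f(xy)$, and then apply (C2). We get a point $p_r(x)$ that is absolutely close to $C(f_*P)$ for every maximal vertex $P$ with $d(x,C(P))\leq r$, the bound depending only on $r$.

Fix $r_0$ such that $d(1,C(P_i))\leq r_0$ for all $i$, and define $F(x):=p_{r_0}(x)$. By \eqref{eq:pin}, $p_r(x)$ is absolutely close to $F(x)$ for each $r\geq r_0$. So for each $r$ there is an absolute $r'$ such that, for all maximal vertices $P$,
\begin{equation}\label{eq:near}
d(x,C(P))\leq r\quad\implies\quad d(F(x),C(f_*P))\leq r'.
\end{equation}

If $y$ is adjacent to $x$ then \eqref{eq:near} puts both $F(x)$ and $F(y)$ absolutely close to every $C(f_*P_i^x)$. By \eqref{eq:pin}, $F$ is Lipschitz with an absolute constant. By Lemma~\ref{lem:closure}, $f(x)$ is uniformly close to every $C(f_*P_i^x)$, so $f$ is uniformly close to $F$.

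Define $\bar F$ in the same way from $\bar f$ and the full class $\cK'$. Two applications of \eqref{eq:near} show that $\bar F(F(x))$ is absolutely close to every $C(P_i^x)$. So it is absolutely close to $x$. The same holds for $F\circ\bar F$. There are finitely many full classes, so this proves \eqref{it:uniform}.

The map $F$ can be chosen to depend only on the class $g\in\QI(W)$ of $f$. Denote it by $F_g$. Since every representative of $g$ is uniformly close to $F_g$, the maps $F_gF_{g'}$ and $F_{gg'}$ are absolutely close. Likewise, $F_w$ is absolutely close to translation by $w\in W$.

Let the vertex set of $X$ be the $\QI(W)$--orbit of the tuple $\xi:=(P_1,\dots,P_l)$. By \eqref{eq:pin}, the vertex $g\xi$ determines $F_g(1)$ up to absolute error. Conversely, only finitely many vertices $g\xi$ have $F_g(1)$ in a given ball, since only finitely many parallel sets meet a ball.

Let $S:=\{g\mid d(1,F_g(1))\leq\rho\}$, where $\rho$ is large enough that $S$ contains the generators of $W$ and $\QI(W)=WS$. Join $g\xi$ to $gs\xi$ for all $g\in\QI(W)$ and $s\in S$. Then $\QI(W)$ acts on $X$ by automorphisms, and $X$ is connected because $S$ generates. Every neighbor $g\xi$ of $\xi$ has $F_g(1)$ absolutely close to $1$, so $X$ is locally finite. The group $W$ acts with finite stabilizers and finitely many orbits. For $g\in\QI(W)$ and $w\in W$, the vertex $gw\xi$ is at absolutely bounded distance from $F_g(w)\xi$. So the orbit map $w\mapsto w\xi$ identifies the class $g$ with its action on $X$. This proves \eqref{it:graph}.

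A finitely generated group quasiisometric to $W$ has a proper, cobounded quasi-action on $W$. This gives a homomorphism to $\QI(W)$, and so an action on $X$. The maps in the quasi-action have common constants, so they are within a common distance of the corresponding maps $F_g$. Hence the action on $X$ is proper and cocompact. This proves \eqref{it:groups}, and it remains to prove the claims.

\begin{claimproof}{\ref{cl:progress}}
Since $T$ is not small, it has at least two vertices. The complement graph of $T$ is connected, so it has a closed walk, of length $\ell$ say, that visits every vertex. Take $N:=r\ell$, and choose one letter from each of the $N$ subwords, following the walk $r$ times around. Consecutive chosen letters do not commute, so the chosen letters appear in the same order in every reduced word for $x$.

If $x$ is a product of $r$ small elements then, after cancellation, it has a reduced word made of $r$ blocks with small supports. One block contains $\ell$ consecutive chosen letters. Its support contains $T$, which is a contradiction.
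\end{claimproof}

\begin{claimproof}{\ref{cl:connected}}
The \emph{cone} of $x$ is the connected set of elements that have $x$ as a prefix. No cone is contained in $B$. To see this, append to $x$ a generator that is not a descent, continue along a long walk in the complement graph of $\Gamma$ that visits all vertices many times, and apply Claim~\ref{cl:progress}.

Suppose that $W-B$ is disconnected, and color its components with two colors, using both. Call $x$ \emph{mixed} if its cone contains both colors. Otherwise, give $x$ the one color that occurs in its cone. The identity is mixed, and prefixes of mixed elements are mixed. All mixed elements lie in $B$, because the cone of an element outside $B$ is disjoint from $B$.

For mixed $x$, let $T(x)$ be the union of the supports of $x^{-1}y$, over all mixed $y$ in the cone of $x$. Choose $x$ so that $T:=T(x)$ is minimal. Then $T(y)=T$ for every mixed $y$ in its cone. So $x$ can be extended, through mixed elements, by arbitrarily many successive words that each have support $T$. If $T$ has exactly one factor then it is small, by Claim~\ref{cl:progress}. Otherwise it is a clique or a thick join, and again it is small.

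Replace $x$ by its extension by one word with support $T$. For a mixed $y$ in the cone of $x$, let $Z_y$ be the union of $T$ and the descents of $y$. A descent outside $T$ must commute with all of $T$. Hence $Z_y$ has the same core as $T$, and is small.

Consider the generators $t$ that are not descents of $y$. If $t\notin Z_y$ then $yt$ is not mixed. If $t$ and $t'$ are adjacent, and neither $yt$ nor $yt'$ is mixed, then they have the same color, since both cones contain the cone of $ytt'$. Now $\Gamma-Z_y$ is connected and contains a neighbor of every vertex of $Z_y$. So all of the elements $yt$ that are not mixed have the same color $\chi(y)$.

Suppose that $ys$ is mixed and longer than $y$. Choose $t\notin Z_y$ adjacent to $s$. Then $yst$ lies in the cone of $yt$, so $\chi(ys)=\chi(y)$. Thus $\chi$ is constant on the mixed elements in the cone of $x$. A geodesic from $x$ to a point of its cone outside $B$ has a last mixed element, so every such point has color $\chi(x)$. This contradicts the fact that $x$ is mixed.
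\end{claimproof}

\begin{claimproof}{\ref{cl:detour}}
For $x\in W$, let $\cG_x$ be the subgraph spanned by the vertices of the form $xW_Tx^{-1}$. It is connected, because $\cK$ is a class and intersections of stable sets are stable. For each generator $s$, the graphs $\cG_x$ and $\cG_{xs}$ share a vertex. Indeed, since $\cK$ is full, there is $T\in\cK$ such that either $s\in T^\infty$, or $s\notin T^\infty$ and $s$ is adjacent to a non-edge of $T$. Then $s$ normalizes the special subgroup on $T^\infty$, or on the core of $T^\infty\cap\lk(s)$, respectively.

For a non-edge $u$, define
\[B_u:=\bigcup\{\,W_{\lk(u)}W_Z\mid Z\supset u\text{ is $\cK$--small}\,\}.\]
This set is closed under prefixes. Its elements are products of two small elements, since $\lk(u)$ is a clique or lies in the thick join $\st(u)$. By Claim~\ref{cl:connected}, $W-B_u$ is connected.

If $W_u\leq N(Q)$ for some $Q=xW_Tx^{-1}\in\cG_x$, then $u\subset\st(T)$ and $x\in W_{\lk(u)}W_{\st(T)}$, by (P2). So $x\in B_u$. Thus, for $x\notin B_u$, no vertex of $\cG_x$ is normalized by $W_u$.

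Next we show that a maximal vertex $P$ that does not contain $W_u$ belongs to $\cG_x$ for some $x\notin B_u$. Write $P=yW_Ty^{-1}$, with $y$ shortest in $yW_T$. Let $T_1,\dots,T_m$ be the factors of $T$, and let $w_i$ be the element given by (P4) for $T_i$. Put $x:=y(w_1\cdots w_m)^N$, with $N>n$. This expression is reduced, and $P\in\cG_x$.

Suppose that $x\in B_u$. Then $x$ has a reduced expression $gz$, with $g\in W_{\lk(u)}$ and $z\in W_Z$ for some $\cK$--small $Z\supset u$. The walls crossed by $g$ have their reflections in $W_{\lk(u)}$. Those crossed by $z$ have their reflections in $gW_Zg^{-1}$.

{\bf Case 1:} For some $i$, a wall crossed by the last copy of $w_i$ is crossed by $g$. Since $T_i$ is irreducible and $N>n$, the walls crossed by the first copy of $w_i$ precede this wall in every reduced word for $x$. So they are also crossed by $g$. By (P4), $yW_{T_i}y^{-1}$ commutes with $W_u$, and so $W_u\leq yW_{\st(T_i)}y^{-1}$. The set $\st(T_i)$ is $\cK$--small and contains $T$, so its core is $T$, by maximality. Hence $W_u\leq P$.

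{\bf Case 2:} For every $i$, all walls crossed by the last copy of $w_i$ are crossed by $z$. By (P4), $P\leq gW_{Z^\infty}g^{-1}$. Equality holds, by maximality, and again $W_u\leq P$.

Both cases contradict the assumption on $P$, so $x\notin B_u$.

Finally, by (P3) there are lines $L,L'\leq M$ with $L\not\leq P$ and $L'\not\leq P'$. Let $B$ and $B'$ be the corresponding translates of sets $B_u$. Their complements are connected. The complements also intersect, since the elements of $B\cup B'$ are products of boundedly many small elements, and by Claim~\ref{cl:progress} this is not true of $W$. So there is an edge path $x_0,\dots,x_j$ in $(W-B)\cup(W-B')$ with $P\in\cG_{x_0}$ and $P'\in\cG_{x_j}$. The union of the graphs $\cG_{x_i}$ is connected, and none of its vertices is normalized by $M$.
\end{claimproof}

\begin{claimproof}{\ref{cl:bounded}}
Call a parabolic subgroup \emph{relevant} if it is virtually contained in neither $P$ nor $P'$. Say that a path from $P$ to $P'$ \emph{avoids} $M$ if none of its vertices is normalized by $M$.

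We first show that for every parabolic subgroup $M_0$ there is a finite subgraph of $\cG$ that contains a path avoiding $M$, for each relevant $M\leq M_0$. Induct on the size of the type of $M_0$. If $M_0$ is not relevant then there is nothing to prove. Otherwise, Claim~\ref{cl:detour} gives a path avoiding $M_0$. A subgroup $M\leq M_0$ that is not avoided by this path lies in $M_0\cap N(Q)$ for one of its finitely many vertices $Q$. These are proper parabolic subgroups of $M_0$, so the inductive hypothesis applies to them.

Let $\Theta$ be the finite subgraph obtained for $M_0=W$, and let $m$ be its number of vertices. We show that $c:=2^mn$ suffices.

Suppose that more than $c$ walls separate $C(f_*P)$ from $C(f_*P')$. For each such wall $H$, let $\Theta_H$ be the set of vertices $Q$ of $\Theta$ such that $H$ crosses $C(f_*Q)$. If $Q$ and $Q'$ are adjacent then $C(f_*Q)$ meets $C(f_*Q')$. Therefore every path in $\Theta$ from $P$ to $P'$ meets $\Theta_H$.

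More than $n$ of the walls have the same set $\Theta_H$, so there are two of them, $H$ and $H'$, that do not cross. Their reflections generate an infinite dihedral subgroup of
\[M':=\bigcap_{Q\in\Theta_H}N(f_*Q).\]
This dihedral subgroup has points arbitrarily deep on both sides of $H$. So $M'$ lies in no bounded neighborhood of $C(f_*P)$, and in no bounded neighborhood of $C(f_*P')$.

Put $M:=\bigcap_{Q\in\Theta_H}N(Q)$. By Lemma~\ref{lem:closure} and (P3), $f(M)$ is at finite Hausdorff distance from $M'$. Hence $M$ is relevant, and some path in $\Theta$ avoids it. That path misses $\Theta_H$, which is a contradiction.
\end{claimproof}
\end{proof}

When $h=1$, a small set is a clique or lies in a thick join. Indeed, if its core is nonempty and lies in a thick join, then either the set is itself a thick join, or it lies in the thick join $\st(Z^\infty)$. A separating clique is impossible, since $W$ is 1--ended. So in this case the hypothesis is just that no subset of a thick join separates $\Gamma$.

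\begin{example}\label{ex:crown}
For $m\geq5$, let $\Gamma$ have vertices $a_1,\dots,a_m,b_1,\dots,b_m$, with $a_i$ adjacent to $b_j$ when $i\neq j$. This graph is triangle-free. Its maximal thick joins are $\{a_i\}_{i\in I}*\{b_j\}_{j\notin I}$, for $2\leq|I|\leq m-2$. They form a single full class, so $h=1$. The complement of each is another thick join, which contains a neighbor of every vertex of the first. So no small set separates, and Theorem~\ref{main} applies.

Now replace each vertex of $\Gamma$ by an edge, both ends of which inherit its neighbors. The new graph also satisfies the hypotheses, because its separating sets and the cores of its thick joins come from those of $\Gamma$. Exchanging the two ends of one of the new edges is a graph automorphism that fixes the star of a non-adjacent vertex $s$. Applying it on one side of a wall labelled $s$ gives an automorphism of the Cayley graph with unbounded displacement. This can be done independently in infinitely many disjoint halfspaces, so the quasiisometry group is uncountable.
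\end{example}

\begin{example}
There are also examples with $h>1$. Behrstock, \c{C}i\c{c}eksiz, and Falgas-Ravry \cite{BCF} found an interval of values of $\lambda$, below the threshold for quadratic divergence, for which the random graph $G(n,\lambda/\sqrt n)$ has $h=2$ with probability tending to one. In this range each component of the square graph covers only polylogarithmically many vertices \cite{BFS}, and pairs of vertices have $O(\log n)$ common neighbors. So small sets have polylogarithmic size, while a separating set needs on the order of $\sqrt n$ vertices. Theorem~\ref{main} therefore applies to these groups of cubic divergence.
\end{example}

\section{Further remarks}

The hypothesis of Theorem~\ref{main} cannot be omitted. In a RAAG defined by a tree, let $a$ be a leaf with neighbor $b$. The automorphism $a\mapsto ab^m$ multiplies the translation length of $a$ by $m+1$, so conclusion \eqref{it:uniform} fails. That conclusion is a quasiisometry invariant, so it also fails for all of the RACGs classified in \cite{Cas}.

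We do not claim that the hypothesis is necessary. The familiar sources of distortion are twists, which require an edge group whose centralizer is infinite. It would be interesting to know whether a thick, irreducible RACG is rigid whenever it has no splitting over a subgroup that virtually has infinite centralizer. For a splitting over a product of two non-elementary hyperbolic groups, this seems to require a rigidity theorem for patterns of subgroups in the factors.

If $W$ has finite index in $\QI(W)$ then Theorem~\ref{main} shows that every finitely generated group quasiisometric to $W$ is commensurable to it, modulo a finite normal subgroup. In general, the theorem reduces the promotion of quasiisometry to commensurability to a question about the uniform lattices in the single locally compact group $\operatorname{Aut}(X)$. We leave that question open.

\begin{thebibliography}{99}

\bibitem{AM} Y.~Antol\'in and A.~Minasyan, \emph{Tits alternatives for graph products}, J. Reine Angew. Math. \textbf{704} (2015).

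\bibitem{BBP} S.~Bader, O.~Bensaid, and H.~Petyt, \emph{From branching quasiflats to flats in CAT(0) cube complexes}, arXiv:2605.10248.

\bibitem{BCF} J.~Behrstock, R.~A.~\c{C}i\c{c}eksiz, and V.~Falgas-Ravry, \emph{A threshold for relative hyperbolicity in random right-angled Coxeter groups}, arXiv:2407.12959.

\bibitem{BFS} J.~Behrstock, V.~Falgas-Ravry, and T.~Susse, \emph{Square percolation and the threshold for quadratic divergence in random right-angled Coxeter groups}, Random Structures Algorithms \textbf{60} (2022).

\bibitem{BHS17asdim} J.~Behrstock, M.~F.~Hagen, and A.~Sisto, \emph{Asymptotic dimension and small-cancellation for hierarchically hyperbolic spaces and groups}, Proc. Lond. Math. Soc. \textbf{114} (2017).

\bibitem{BHS17} J.~Behrstock, M.~F.~Hagen, and A.~Sisto, \emph{Hierarchically hyperbolic spaces, I: Curve complexes for cubical groups}, Geom. Topol. \textbf{21} (2017).

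\bibitem{BHS17cox} J.~Behrstock, M.~F.~Hagen, and A.~Sisto, \emph{Thickness, relative hyperbolicity, and randomness in Coxeter groups}, with an appendix written jointly with P.-E.~Caprace, Algebr. Geom. Topol. \textbf{17} (2017).

\bibitem{BHS21} J.~Behrstock, M.~F.~Hagen, and A.~Sisto, \emph{Quasiflats in hierarchically hyperbolic spaces}, Duke Math. J. \textbf{170} (2021), arXiv:1704.04271.

\bibitem{BKS} M.~Bestvina, B.~Kleiner, and M.~Sageev, \emph{The asymptotic geometry of right-angled Artin groups, I}, Geom. Topol. \textbf{12} (2008).

\bibitem{BX} J.~Bounds and X.~Xie, \emph{Quasi-isometric rigidity of a class of right-angled Coxeter groups}, Proc. Amer. Math. Soc. \textbf{148} (2020).

\bibitem{Cas} C.~H.~Cashen, \emph{RAAGedy right-angled Coxeter groups II: in the quasiisometry class of the tree RAAGs}, Proc. Amer. Math. Soc., arXiv:2504.06911.

\bibitem{CDEK} C.~H.~Cashen, P.~Dani, A.~Edletzberger, and A.~Karrer, \emph{RAAGedy right-angled Coxeter groups}, arXiv:2506.16789.

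\bibitem{Dani} P.~Dani, \emph{The large-scale geometry of right-angled Coxeter groups}, arXiv:1807.08787.

\bibitem{Dav} M.~W.~Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem{Edl} A.~Edletzberger, \emph{Quasi-isometries for certain right-angled Coxeter groups}, arXiv:2112.10463.

\bibitem{GHPS} A.~Goldsborough, M.~Hagen, H.~Petyt, and A.~Sisto, \emph{Induced quasi-isometries of hyperbolic spaces, Markov chains, and acylindrical hyperbolicity}, with an appendix by J.~Russell, arXiv:2309.07013.

\bibitem{Hua17a} J.~Huang, \emph{Top-dimensional quasiflats in CAT(0) cube complexes}, Geom. Topol. \textbf{21} (2017).

\bibitem{Hua17b} J.~Huang, \emph{Quasi-isometric classification of right-angled Artin groups, I: The finite out case}, Geom. Topol. \textbf{21} (2017).

\bibitem{HK} J.~Huang and B.~Kleiner, \emph{Groups quasi-isometric to right-angled Artin groups}, Duke Math. J. \textbf{167} (2018).

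\bibitem{Lev19} I.~Levcovitz, \emph{A quasi-isometry invariant and thickness bounds for right-angled Coxeter groups}, Groups Geom. Dyn. \textbf{13} (2019).

\bibitem{Lev22} I.~Levcovitz, \emph{Characterizing divergence and thickness in right-angled Coxeter groups}, J. Topol. \textbf{15} (2022).

\bibitem{Mu} Z.~Mu, \emph{Linear connectivity of boundaries of right-angled Coxeter groups}, arXiv:2611.23692.

\bibitem{NT} H.~T.~Nguyen and H.~C.~Tran, \emph{On the coarse geometry of certain right-angled Coxeter groups}, Algebr. Geom. Topol. \textbf{19} (2019).

\bibitem{Oh} S.~Oh, \emph{Quasi-isometry invariants of weakly special square complexes}, Topology Appl. \textbf{307} (2022).

\bibitem{RS} K.~Rafi and S.~Schleimer, \emph{Curve complexes are rigid}, Duke Math. J. \textbf{158} (2011).

\end{thebibliography}
\end{document}
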